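\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Speed of invasion in infinite volume]
{A generalised contact process with exchange of particles:\\ Speed of invasion in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invasion of $\Z^d$ by a population which evolves according to a generalised
contact process and to an exchange dynamics of rate $N^2$. The linearised hydrodynamic
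equations predict a speed $2\sqrt a$, where $a$ is the growth rate at low density. We prove
that, in every dimension and direction, the asymptotic speed of the particle system is
\[
2\sqrt a\Big(1-\frac{\pi^2}{2\ell_N^2}\Big)+O\Big(\frac1{\log^3N}\Big),\qquad
\ell_N=d\log N+\frac{3(d+1)}2\log\log N .
\]
For $d=1$ this is the two-term correction conjectured by Brunet, Derrida, Mueller and Munier.
For $d\ge2$ the coefficient of $\log\log N$ differs from its one-dimensional value $3$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the speed at which a population spreads through an infinite habitat, when
it evolves as a generalised contact process with exchange of particles. This dynamics was
studied by Kuoch, Mourragui and Saada \cite{KMS}. It adds a rapid stirring to the
\textit{contact process with random slowdowns} (CPRS) of Kuoch \cite{K}.
\smallskip

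\noindent
The CPRS describes the \textit{sterile insect technique}, in which sterilised males are
released to lower the fertility of a pest. A site of $\Z^d$ hosts no insect (state $0$), wild
ones (state $1$), sterile ones (state $2$), or both kinds (state $3$). Sterile insects arrive
at rate $r$ and disappear at rate $1$. Wild insects disappear at rate $\delta$. They colonise
each neighbouring site at rate $\lambda_1$, or at the lower rate $\lambda_2$ if they share
their own site with sterile insects. Finally, the contents of two neighbouring sites are
exchanged at rate $N^2$. In \cite{K,KMS} one has $\delta=1$; we allow any $\delta\ge0$.
\smallskip

\noindent
When space is divided by $N$, the densities of the states converge to the solution of a system
of reaction-diffusion equations \cite{KMS}; see \cite{MSV} for hydrostatics. Near the
equilibrium without wild insects, the equations for states $1$ and $3$ become
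\begin{equation}\label{eq:lin}
\begin{cases}
\partial_t\rho_1=\Delta\rho_1+\frac{2d}{1+r}(\lambda_1\rho_1+\lambda_2\rho_3)+\rho_3-(r+\delta)\rho_1,\\[2pt]
\partial_t\rho_3=\Delta\rho_3+\frac{2dr}{1+r}(\lambda_1\rho_1+\lambda_2\rho_3)+r\rho_1-(1+\delta)\rho_3 .
\end{cases}
\end{equation}
The reaction matrix has leading eigenvector $(1,r)$, with eigenvalue
\begin{equation}\label{eq:a}
a=2d\,\frac{\lambda_1+r\lambda_2}{1+r}-\delta .
\end{equation}
If $a>0$, the release is too weak to eradicate the pest, and \eqref{eq:lin} predicts an
invasion at speed $2\sqrt a$.
\smallskip

\noindent
Our goal is to find how far the particle system departs from this prediction. The question of
what lies beyond the hydrodynamic limit is raised in \cite{KMS}. On a bounded time interval,
the corrections are typically polynomially small in $N$; see \cite{JM,LS} for non-equilibrium
fluctuations. In infinite volume and at large times the situation is different. The invasion is
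driven by a region where there are only a few particles, so that the correction is
\textit{logarithmic}. We determine its first two terms, in all dimensions.
\smallskip

\noindent
Lattice gases with reactions and rapid stirring go back to \cite{DFL}, and their long time
behaviour was studied in \cite{DN}. For a one-dimensional model with births and stirring,
Bramson et al.\ \cite{BCD} proved that the microscopic speed converges to the minimal speed of
the limiting equation. A shape theorem for the contact process with stirring, at large birth
rates, is proved in \cite{MMS}. Brunet and Derrida \cite{BD} discovered that the convergence
of the speed should be very slow. With Mueller and Munier \cite{BDMM}, they conjectured that a
one-dimensional front with $n$ particles per unit length, normalised to have limiting speed
$2$, moves at speed
\begin{equation}\label{eq:BDMM}
2-\frac{\pi^2}{\log^2n}+\frac{6\pi^2\log\log n}{\log^3n}+\cdots .
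\end{equation}
The first correction was established by B\'erard and Gou\'er\'e \cite{BG} for branching random
walks with selection. Mueller, Mytnik and Quastel \cite{MMQ} established it for the KPP
equation with noise, with an error of the same order as the second correction. The second
correction was identified for branching Brownian motions with absorption \cite{BBS} and with
selection \cite{M}, on the time scale $\log^3n$. All these works are one-dimensional.
\smallskip

\noindent
To our knowledge, the second term in \eqref{eq:BDMM} had not been proved for the asymptotic
speed of a model with local saturation, and neither term was known for a lattice gas with
stirring. We prove both, with an error $O(\log^{-3}n)$. We also find that in dimension $d$,
with $n$ particles per unit volume, the constant $6$ must be replaced by $3(d+1)$. We have not
seen this law predicted before. It comes from the transverse directions: an unbounded front
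profits from rare advances which occur far from each other.
\smallskip

\noindent
Our tools are the following. We observe the process in a moving strip, with a sine weight, as
suggested by \cite{BD} and done in \cite{MMQ,BBS,M}. We separate genealogy from motion as in
\cite{DN,LV}. From directed polymers \cite{CV,La} we borrow a coarse-graining in diffusive
cells and the use of fractional moments. The main point is to show that over a time of order
$\log^3N$, in a cell of width of order $\log^{3/2}N$, the front deviates from a deterministic
motion by only $O(1)$, with exponential tails on both sides. For $d\ge3$ a second moment bound
on collisions is too weak for this, and we replace it by a fractional moment along one
ancestral line. Stirring is controlled by a heat kernel bound which holds conditionally on that
line.
\smallskip

\noindent
Section \ref{sec:model} defines the model and Section \ref{sec:results} states the results.
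Section \ref{sec:outline} reduces the proof to two estimates on one time block. Section
\ref{sec:tools} contains estimates on stirring and on Brownian motion, from which the two block
estimates are derived in Sections \ref{sec:upper} and \ref{sec:lower}. They are iterated in
Section \ref{sec:iterate}.

\section{Description of the model}\label{sec:model}

\subsection{The infinitesimal generator}
A configuration is a pair $(\xi,\omega)$ of elements of $\{0,1\}^{\Z^d}$, which record the
presence of wild and of sterile insects. We identify $\xi$ with the set $\{x:\xi(x)=1\}$ of
\textit{wild sites}. Fix $\lambda_1\ge\lambda_2\ge0$, $r\ge0$ and $\delta\ge0$, and put
$\lambda(0)=\lambda_1$, $\lambda(1)=\lambda_2$. The generator is $N^2\mathcal L+\mathbb L$,
where
\begin{align*}
\mathcal Lf(\xi,\omega)&=\sum_{\{x,x'\}:\,x\sim x'}\big[f(\xi^{x,x'},\omega^{x,x'})-f(\xi,\omega)\big],\\
\mathbb Lf(\xi,\omega)&=\sum_x\big(r(1-\omega(x))+\omega(x)\big)\big[f(\xi,\omega^x)-f(\xi,\omega)\big]\\
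&\quad+\sum_x\Big((1-\xi(x))\sum_{x'\sim x}\xi(x')\lambda(\omega(x'))+\delta\xi(x)\Big)
\big[f(\xi^x,\omega)-f(\xi,\omega)\big].
\end{align*}
Here $x\sim x'$ means that $x,x'$ are nearest neighbours. The superscript $x,x'$ exchanges two
coordinates, and the superscript $x$ flips one.

\subsection{The graphical construction}\label{subsec:graph}
We use independent Poisson processes of marks. Each edge carries \textit{exchange} marks at
rate $N^2$. Each site carries \textit{death} marks at rate $\delta$, \textit{release} marks at
rate $r$ and \textit{removal} marks at rate $1$. These set $\xi=0$, $\omega=1$ and $\omega=0$
respectively. Each site also sends \textit{arrows} to each neighbour at rate $\lambda_1$. An
arrow is \textit{strong} with probability $\lambda_2/\lambda_1$, and it is \textit{active} if
it is strong or if $\omega=0$ at its tail.

Put a distinct \textit{label} on each site at time $0$, and let the exchange marks move the
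labels. Given the exchange marks, the other marks seen by distinct labels are independent
Poisson processes, an arrow being seen by the label at its tail. An \textit{open path} follows
labels, may jump along active arrows, and meets no death mark. Then $\xi_t$ is the set of
endpoints at time $t$ of the open paths issued from $\xi_0$. Lowering $\omega_0$ creates more
open paths. We write $\mathcal F_t$ for the $\sigma$-field of the marks up to time $t$.

\section{The results}\label{sec:results}

\subsection{Notation}
We assume throughout that $a>0$, see \eqref{eq:a}. The process \textit{survives} if
$\xi_t\ne\emptyset$ for all $t$. For a unit vector $e\in\R^d$, the macroscopic position of the
front is
\[
R_t(e)=\max\{x\cdot e/N:\ x\in\xi_t\}.
\]
Define
\begin{equation}\label{eq:cN}
\ell=\ell_N=d\log N+\frac{3(d+1)}2\log\log N,\qquad
c_N=2\sqrt a\Big(1-\frac{\pi^2}{2\ell_N^2}\Big).
\end{equation}
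The letters $c,C$ denote positive constants which depend only on
$d,\lambda_1,\lambda_2,r,\delta$. We write $f\asymp g$ if $cg\le f\le Cg$.

\subsection{The speed of invasion}
\begin{theorem}\label{th:main}
Let $d\ge1$. There exist $C$ and $N_0$ such that the following holds for all $N\ge N_0$, all
finite nonempty $\xi_0$ and all $\omega_0$. The process survives with positive probability,
and for every unit vector $e$, almost surely on survival,
\[
c_N-\frac C{\log^3N}\le\liminf_{t\to\infty}\frac{R_t(e)}t\le
\limsup_{t\to\infty}\frac{R_t(e)}t\le c_N+\frac C{\log^3N}.
\]
\end{theorem}

\noindent
In terms of $n=N^d$, the speed is thus
\[
\sqrt a\,\Big(2-\frac{\pi^2}{\log^2n}+\frac{3(d+1)\pi^2\log\log n}{\log^3n}
+O\Big(\frac1{\log^3n}\Big)\Big).
\]

\begin{corollary}\label{cor:ball}
With a larger $C$, almost surely on survival and for all large $t$, the convex hull of
$\xi_t/(Nt)$ lies between the Euclidean balls of centre $0$ and radii $c_N\pm C/\log^3N$.
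\end{corollary}

\begin{remark}\rm
The case $\lambda_1=\lambda_2$ is the contact process with stirring. If moreover $\delta=0$ and
$d=1$, it is the model of \cite{BCD}. Replacing $N$ by $2N$ changes $c_N$ by a quantity of
order $\log^{-3}N$, so the error term is at the natural scale. We do not identify the term of
that order, and we do not claim that $R_t(e)/t$ converges.
\end{remark}

\section{Outline of the proof of Theorem \ref{th:main}}\label{sec:outline}

From now on $N$ is large, time is multiplied by $a$, and the site $x$ is placed at
$\sqrt a\,x/N$. In these units a label approximates a Brownian motion with generator $\Delta$,
the growth rate is $1$, and a unit cube contains $\asymp n=N^d$ sites. Fix $e$ and put $k=d-1$.
A point $x$ has a longitudinal coordinate $y(x)=x\cdot e$ and an orthogonal coordinate
$z(x)\in\R^k$, for which we use the sup norm. If $d=1$, statements on $z$ are void. All
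estimates will be uniform in $e$ and in the choice of the origin. Set
\[
T=\lfloor\ell^3/100\rfloor,\qquad W=\sqrt T,\qquad
\beta_L=\sqrt{1-\pi^2/L^2},\qquad\beta=\beta_\ell .
\]
We have to show that the speed is $2\beta+O(1/T)$. The definition of $\ell$ is used only
through
\begin{equation}\label{eq:balance}
e^{\ell}\asymp n\,\ell^3\,W^k ,
\end{equation}
together with $\ell\sim\log n$.

Informally, $2\beta$ is the speed at which a strip of width $\ell$ can carry a stationary
branching population. Saturation at its rear boundary limits the flux through its front
boundary to about $ne^{-\ell}$ per unit area and time. Relation \eqref{eq:balance} says that
about one particle crosses the front boundary in a cell of width $W$ during a time $T$.
\smallskip

\noindent$\bullet$ \textit{The upper bound.} For $i\in\Z^k$, the \textit{cell} $Q_i$ is the
set of sites with $z\in W(i+[-\frac12,\frac12)^k)$. Let
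\[
\varphi_L(y)=2+\big(y\wedge(L-y)\big)^+,\qquad
w(y)=e^{\beta y}\varphi_\ell(y)\one_{\{y>0\}} .
\]
The function $w$ is nondecreasing. The \textit{height} of $\xi$ in $Q_i$ is
\[
H_i(\xi)=\inf\Big\{p\in\R:\ \sum_{x\in\xi\cap Q_i}w(y(x)-p)\le e^{\beta\ell}\Big\},
\]
which equals $-\infty$ if the cell is empty. Every $x\in\xi\cap Q_i$ satisfies
$y(x)\le H_i(\xi)+\ell$.

\begin{proposition}\label{prop:upper}
If $\xi_0$ is finite and $H_i(\xi_0)\le|i|$ for all $i$, then for all $\omega_0$ and $h\ge0$,
\[
\Pb\big(H_0(\xi_T)>2\beta T+h\big)\le Ce^{-h/8}.
\]
\end{proposition}

\noindent$\bullet$ \textit{The lower bound.} A \textit{seed at} $p\in\R$ is a set $A$ of sites
with $|z|\le W$ and $y-p\in[\ell/3,2\ell/3]$, such that
\[
\sum_{x\in A}e^{y(x)-p}\ge e^\ell/\ell .
\]
Given a \textit{level} $h\in[0,\ell/100]$, put $L=\ell-2h$. For a path $X$ put
$Y_t=y(X_t)-2\beta_Lt$. The path is \textit{confined} as long as $0<Y_t<L$ and $|z(X_t)|\le2W$.
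It is \textit{successful} if it is confined on $[0,T]$, $|z(X_T)|\le W$ and
$Y_T\in[0.45\ell,0.55\ell]$.

\begin{proposition}\label{prop:lower}
There are constants $c_0\in(0,1)$ and $\theta>0$ with the following property. Let $A$ be a seed
at $0$, $\omega_0\equiv1$ and $h\in[0,\ell/100]$. With probability at least $1-Ce^{-\theta h}$,
the set $A'$ of endpoints of successful open paths issued from $A$ satisfies
\[
\sum_{x\in A'}e^{y(x)-2\beta_LT}\ge c_0\,e^{\ell-h}/\ell .
\]
\end{proposition}

\noindent
These propositions are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Both say that an
error of order one is made in time $T$, which leads to the error $O(1/T)$ on the speed.

\section{Estimates on stirring and on Brownian motion}\label{sec:tools}

A quantity is \textit{negligible} if it is $O(\exp(-N^c))$. It remains so after multiplication
by $\exp(C\ell^5)$. This bounds all the weights, and all the numbers of terms, by which we shall
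multiply such errors. Put $\eps=N^{-1/5}$. For a nonnegative functional $F$ on paths, let
$F^+(\gamma)$ and $F^-(\gamma)$ be the supremum and the infimum of $F$ over the paths within
uniform distance $\eps$ of $\gamma$.

\subsection{One and two lines}
A \textit{schedule} is a finite list of times, each with a lattice direction. It is
\textit{short} if it has at most $N^{1/10}$ entries. A \textit{line} follows the exchange marks
and, at each time of its schedule, jumps to the neighbouring site in the given direction. In
this subsection schedules are deterministic, distinct lines have no scheduled time in common,
and times are at most $T$.

\begin{lemma}\label{lem:nash}
Let $X$ be a line, and let $X'$ be a line which at time $u$ is at a site other than $X_u$.
Condition on the whole trajectory of $X$ and on the exchange marks up to time $u$. The
probability that $X'$ avoids $X$ on $[u,t)$ and is at a prescribed site just before $t$ is at
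most $C(1+N^2(t-u))^{-d/2}$.
\end{lemma}

\begin{proof}
Given $X$, the exchange marks on edges which do not contain the current site of $X$ are still
Poisson. Let $f_s$ be the conditional law of $X'_s$, killed on meeting $X$. Between the jumps
of $X$ and the scheduled jumps of $X'$, it solves the heat equation on the graph
$\Z^d\setminus\{X_s\}$, with edge rates $N^2/a$. At each of these jumps its values are moved
injectively, and at most one is deleted. Thus no $\ell^p$ norm increases.

Nash's inequality $\|f\|_2^{2+4/d}\le C\|\nabla f\|_2^2\|f\|_1^{4/d}$ holds on
$\Z^d\setminus\{x\}$. For $d\ge2$, extend $f$ to $x$ by its value at a neighbour, and use that
the neighbours of $x$ are joined by short paths avoiding $x$. For $d=1$, use reflection on each
half-line. Nash's differential inequality (see \cite{CKS}) then bounds the $\ell^1\to\ell^2$
norm of the evolution over a time $\tau$ by $C(N^2\tau)^{-d/4}$. The adjoint evolution has the
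same form. We conclude by splitting $[u,t]$ into two halves.
\end{proof}

In the next two lemmas, $X$ starts at time $0$. The line $X'$ starts either at a time $u$ from a
neighbour of $X_u$, or at time $u=0$ from any site other than $X_0$. Both schedules are short.

\begin{lemma}\label{lem:couple}
One can construct Brownian motions $B$, $\widetilde B$ with generator $\Delta$, started from
$X_0$ and $0$, such that $\widetilde B$ is independent of $(X,B)$ and the following holds. Put
$B'_t=B_u+\widetilde B_{t-u}$ in the first case, and $B'_t=X'_0+\widetilde B_t$ in the second.
Outside an event of negligible probability, $|X-B|\le\eps$ on $[0,T]$, and $|X'-B'|\le\eps$
until $X'$ meets $X$.
\end{lemma}

\begin{proof}
The exchange jumps of $X$ form a simple random walk $S$. Let $S'$ copy the exchange jumps of
$X'$, except across the edge joining $X'$ to $X$ when they are neighbours. For that direction,
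and for all directions after the meeting, $S'$ uses auxiliary clocks of the same rate. The
counting processes of the jumps of $S$ and $S'$ have constant rates and no common jump. So
$S$ and $S'$ are independent random walks.

In lattice units, the sum of the exchange jumps of $X'$ differs from $S'$ by a martingale. It
has unit jumps, which occur at rate $2N^2/a$ when the lines are neighbours. By Lemma
\ref{lem:nash}, the mean time spent as neighbours is at most $C\sqrt T/N$, from any state. By
the Markov property, this time exceeds $N^{-1/2}$ with negligible probability. Otherwise the
martingale has bracket $O(N^{3/2})$, and by the exponential martingale inequality it exceeds
$N^{0.79}$ with negligible probability. Scheduled jumps add at most $N^{1/10}$ lattice steps.
Finally, by the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, the rescaled walks $S$, $S'$ are
within $N^{-1/4}$ of Brownian motions on $[0,T]$, outside an event of negligible probability.
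\end{proof}

\begin{lemma}\label{lem:meet}
Suppose that $X$ has a scheduled jump at a time $t>u$. Let $\mathcal M$ be the event that the
two lines first meet at time $t$. Let $F$ be a functional of $X$, and $F'$ a functional of $X'$
restricted to $[u,t-1]$, both with values in $[0,e^{\ell^5}]$. Up to negligible terms,
\begin{align}
\E[F\one_{\mathcal M}]&\le C\big(1+N^2(t-u)\big)^{-d/2}\,\E[F^+(B)],\label{eq:meet1}\\
\E[FF'\one_{\mathcal M}]&\le \frac Cn\,
\E\Big[F^+(B)\,F'^+(B')\,e^{-c|B'_{t-1}-B_t|^2}\Big]\qquad\text{if }t-u\ge1.\label{eq:meet2}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from the two previous lemmas. For the second, put
$\rho=|X'_{t-1}-X_t|$. On $\mathcal M$, the line $X'$ moves by at least $\rho/2$ over one of
the two halves of $[t-1,t]$.

Suppose that this happens over the first half. Given $X$, and $X'$ up to time $t-\frac12$, the
event $\mathcal M$ has probability at most $C/n$ by Lemma \ref{lem:nash}. We then apply Lemma
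\ref{lem:couple}. The increment of $B'$ over the first half is independent of $B$ and of the
past of $B'$. Its Gaussian tail gives the last factor in \eqref{eq:meet2}.

For the second half, let $X''$ be the line traced backward from the site $X_t$, from just
before time $t$ to time $t-\frac12$, with the reversed schedule of $X'$. On $\mathcal M$ it
coincides with $X'$. Condition on $X$, on $X'$ up to time $t-1$, and on $X''$. The marks of
$(t-1,t-\frac12)$ away from $X$ are still Poisson. So $X'$ avoids $X$ and reaches
$X''_{t-1/2}$ with probability at most $C/n$. The description of the marks given $X$ is
invariant under time reversal, so Lemma \ref{lem:couple} applies to $X''$. Its displacement is
approximated by a Gaussian variable, independent of $X$ and of $B'$ on $[u,t-1]$. We conclude as
before.
\end{proof}

\subsection{Counting open paths}
Let $b(t)$ be the mean rate of active arrows sent by a label at time $t$, when $\omega_0$ is
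identically $0$ or identically $1$. In both cases $b(t)-\delta/a$ tends to $1$ exponentially
fast. Therefore
\begin{equation}\label{eq:m}
m(t):=\exp\int_0^t\big(b(s)-\delta/a\big)\,ds\asymp e^t .
\end{equation}

\begin{lemma}\label{lem:first}
For any $\omega_0$ and any starting site:
\begin{itemize}
\item[(i)] for $t\le T$ and $0\le F\le e^{\ell^5}$, the mean of the sum of $F$ over open paths
of duration $t$ is at most $Ce^t\,\E[F^+(B)]$, up to a negligible term;
\item[(ii)] for all $t,v\ge0$, the mean number of open paths of duration $t$ whose displacement
reaches $v$ is at most $Ce^{Ct-2v}$.
\end{itemize}
\end{lemma}

\begin{proof}
An open path is a line whose schedule lists the arrows it follows. We integrate over schedules
by the Mecke formula. For (ii), declare all arrows active. The line is then a random walk whose
exponential moments grow at most exponentially in time, uniformly in $N$. Doob's inequality
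gives the claim.

For (i) we may assume $\omega_0\equiv0$. Then the ratio between the rate of all arrows and
$b(t)$ is bounded by a constant $K\ge1$. Let $D$ be the number of scheduled jumps of the line
that land on a label it has already followed. Distinct labels have independent sterile states.
Hence the mean in (i) is at most $m(t)\E[K^DF(X)]$, where the schedule is now a Poisson process
of rate $b$ with uniform directions.

Schedules which are not short contribute a negligible term. Fix a short one, with successive
gaps $\tau_1,\tau_2,\dots$. Condition on $X$ and on the past up to the $(j-1)$th jump. By Lemma
\ref{lem:nash}, the $j$th jump contributes to $D$ with probability at most
$CN^{1/10}(1+N^2\tau_j)^{-1/2}$. This is at most $CN^{-2/5}$ if $\tau_j\ge1/N$. So
$\E[K^D\mid X]\le2K^G$, where $G$ is the number of gaps smaller than $1/N$. For the Poisson
schedule,
\[
\E[K^G;\text{ short}]\le(1+CK/N)^{N^{1/10}}\le2 .
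\]
It remains to apply Lemma \ref{lem:couple} to each short schedule.
\end{proof}

\subsection{Brownian motion in a strip}
Under $P^0_y$, let $Y$ be a real Brownian motion with generator $\partial^2$, started from $y$.
If $Y$ is instead given the drift $-2\beta_L$, Girsanov's formula reads
\begin{equation}\label{eq:girs}
e^t\,\E_y[F]=E^0_y\big[F\,e^{\beta_L(y-Y_t)+\pi^2t/L^2}\big],
\end{equation}
for $F$ depending on the path up to time $t$, and also for bounded stopping times.

For large $L$ let $I=(-2,L+2)$, $L'=L+4$ and $\psi(y)=L'\sin(\pi(y+2)/L')$. Then
$\psi\asymp\varphi_L$ on $[-1,L+1]$. Let $\tau_I$ be the exit time from $I$. Let $q_t(y,v)$ be
the transition density of the killed motion, \textit{multiplied by} $e^{\pi^2t/L'^2}$. Let
$E^\psi_y$ refer to the diffusion with transition density $q_t(y,v)\psi(v)/\psi(y)$, that is,
Brownian motion conditioned to stay in $I$. For integers $0\le i\le j$ define
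\[
\Gamma_j=\sup_{t\in[j,j+1]}e^{-Y_t/2},\qquad
\Gamma_{ij}=\sup\big\{e^{-(L-Y_s)/2-Y_t/2}:\ s\in[i,i+1],\ t\in[j,j+1],\ s\le t\big\}.
\]

\begin{lemma}\label{lem:bm}
\begin{itemize}
\item[(a)] $\int q_t(y,v)\psi(v)\,dv=\psi(y)$ and $\int q_t(y,v)\,dv\le C$.
\item[(b)] $q_t(y,v)\le C\psi(y)\psi(v)/L^3$ if $t\ge L^2$ or $|y-v|\ge L/50$.
\item[(c)] $E^0_y\big[e^{\pi^2\tau_I/L'^2};\ \tau_I\le L^3,\ Y_{\tau_I}=L+2\big]\le C\varphi_L(y)$ for $y\in I$.
\item[(d)] If $y\in[L/4,3L/4]$, then $E^\psi_y[\Gamma_j^{1/d}]\le CL^{-3}$ and
$E^\psi_y[\Gamma_{ij}^{1/d}]\le CL^{-6}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\ge L^2$, (b) follows from the sine expansion of the kernel. For $t\le L^2$, scale $I$ to
the unit interval. Away from the diagonal the kernel has a bounded mixed derivative, and it
vanishes at the boundary. This proves (b). The function $\psi$ is an eigenfunction, which with
(b) proves (a).

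For (c), write $v=(y+2)/L'$ and
\[
g(t,y)=-v\cos(\pi v)+\big(1+2\pi(L^3-t)/L'^2\big)\sin(\pi v).
\]
This function solves $\partial_tg+\partial_y^2g+\pi^2g/L'^2=0$. It is nonnegative for
$t\le L^3$, equals $1$ at $y=L+2$, and satisfies $g(0,y)\le C\varphi_L(y)$. Optional stopping
gives (c).

For (d), the drift of the conditioned diffusion is at most $2/(Y+2)$. So $Y+2$ is dominated by
the norm of a three-dimensional Brownian motion. If $Y$ goes below a level $v\in[0,L/5]$ during
$[j,j+1]$, then $Y_{j+1}\le v+C$ with conditional probability at least $1/2$. By (b), from any
starting point above $L/4$, the first event therefore has probability at most $C(1+v)^3/L^3$.
The symmetric bound holds for going above $L-v'$. Apply the strong Markov property at the first
time in $[i,i+1]$ at which $Y\ge L-v'$. The probability of going above $L-v'$ in $[i,i+1]$ and
afterwards below $v$ in $[j,j+1]$ is then at most $C(1+v)^3(1+v')^3/L^6$. We sum over integers
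$v,v'\le L/5$ against the exponential weights. Larger values contribute $O(e^{-cL})$.
\end{proof}

\section{The upper bound: Proof of Proposition \ref{prop:upper}}\label{sec:upper}

In this section $Y_t=y(X_t)-2\beta t$. Only open paths which end in $Q_0$ with $Y_T>0$ matter.
\smallskip

\noindent\textit{Step 1: Long paths.} The sites of $\xi_0$ satisfy $y\le\ell+1+|z|/W$. So at
most $Cn(W+v)^d$ of them lie within distance $v$ of $Q_0\cap\{y>0\}$. Let $v\ge\ell^4$. By Lemma
\ref{lem:first}(ii), the probability that a path which matters has displacement at least $v$ is
at most $e^{CT-v}\le e^{-v/2}$.

If $h\ge4\ell^4$, take $v=h/4$. Outside the last event, all sites of $\xi_T\cap Q_0$ satisfy
$y\le\ell+1+v/W+v\le h$, and the proposition follows. Assume from now on that $h<4\ell^4$, and
take $v=\ell^4$. At a cost $e^{-h/8}$, we may discard all paths that leave the ball of radius
$C\ell^4$. Negligible terms are then harmless, and we omit them.
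\smallskip

\noindent\textit{Step 2: Origins.} Given a path, let $t_0$ be the least integer such that $Y>0$
on $[t_0,T]$. If $t_0=0$, its \textit{origin} $(t_0,X_{t_0})$ lies in $\{0\}\times\xi_0$.
Otherwise $X_{t_0}$ belongs to the set $O_{t_0}$ of sites with $Y>0$ which are reached by an open
path that starts anywhere at time $t_0-1$ and visits $\{Y\le0\}$. The set $O_{t_0}$ is
$\mathcal F_{t_0}$-measurable.

Each site is used at most once as a starting point. Hence Lemma \ref{lem:first}(i) and Gaussian
tails show that the mean number of points of $O_{t_0}$ in a unit cube at height $Y=y\ge0$ is at
most $Cne^{-cy^2}$. This is where saturation enters.

For $j\ge1$ let $L_j=\ell+h+2j$. Let $M_j$ be the sum of $e^{\beta Y}\varphi_{L_j}(Y)$ over all
possible origins in the cells $Q_i$ with $|i|\le j$. We claim that
\begin{equation}\label{eq:Mj}
\E M_j\le Cj^k(1+h+j)\,e^{j}\,e^{\beta\ell}.
\end{equation}
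Fix such a cell. The sets $O_{t_0}$ contribute at most $CTnW^k$, which is at most
$Ce^{\beta\ell}$ by \eqref{eq:balance}. The sites of $\xi_0$ with $0<y\le|i|$ contribute at most
$CnW^k(1+j)e^j$. For the other sites of $\xi_0$, we use $H_i(\xi_0)\le|i|$ and
$\varphi_{L_j}(y)\le(1+h+3j)\varphi_\ell(y-|i|)$. This proves \eqref{eq:Mj}.

We shall also use that, for $L\ge\ell$,
\begin{equation}\label{eq:growth}
\Big(\frac{\pi^2}{\ell^2}-\frac{\pi^2}{L'^2}\Big)(T+2)
\le\frac{2\pi^2(L'-\ell)}{\ell^3}(T+2)\le\frac{L'-\ell}5 .
\end{equation}

\noindent\textit{Step 3: Escapes.} Let $J(t)$ be the least $j\ge1$ such that the path has stayed
in the cells $|i|\le j$ from its origin until time $t$. The path \textit{escapes} at time $t$
if $Y_t\ge L_{J(t)}$. Suppose that its first escape occurs with $J=j$, and write $L=L_j$. Then
its origin is counted in $M_j$, and it stays in $(0,L)$ until it reaches $L$.

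Fix an origin at height $y\in(0,L)$ and measure time from it. We count the paths whose first
escape occurs in $(t,t+1]$, $t$ an integer, by stopping them at time $t+1$. In Lemma
\ref{lem:first}(i), the Brownian path then stays in $(-1,L+1)$ until it is above $L-1$ at some
time in $[t,t+1]$. By the strong Markov property, with conditional probability at least $c$ it
then leaves $I$ through $L+2$ before time $t+2$. We sum over $t$ and use \eqref{eq:girs},
\eqref{eq:growth} and Lemma \ref{lem:bm}(c). The mean number of these paths is at most
\[
C\,\E_y\big[e^{\tau_I};\ \tau_I\le T+2,\ Y_{\tau_I}=L+2\big]
\le Ce^{\beta(y-L)}\varphi_L(y)\,e^{(L-\ell)/5}.
\]
If $y\ge L$, the escape is immediate, and the right-hand side is at least $1$. Since
$\beta-\frac15\ge\frac34$, \eqref{eq:Mj} shows that an escape has probability at most
\[
C\sum_{j\ge1}j^k(1+h+j)\,e^{j-\frac34(h+2j)}\le Ce^{-h/2}.
\]

\noindent\textit{Step 4: The remaining paths.} A path which does not escape and has $J(T)=j$
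stays in $(0,L_j)$ after its origin. Its weight at time $T$ satisfies
\[
w(Y_T-h)\le e^{-\beta h}e^{\beta Y_T}\varphi_{L_j}(Y_T).
\]
It ends in $Q_0$, so its transverse displacement is at least $(j-1)W$. For Brownian motion this
has probability at most $Ce^{-cj^2}$, independently of the longitudinal coordinate. We apply
Lemma \ref{lem:first}(i), \eqref{eq:girs}, \eqref{eq:growth} and Lemma \ref{lem:bm}(a). The
total weight of these paths has mean at most
\[
Ce^{-\beta h}\sum_{j\ge1}e^{(L_j-\ell)/5-cj^2}\,\E M_j\le Ce^{-h/2}e^{\beta\ell}.
\]
By Markov's inequality, it exceeds $e^{\beta\ell}$ with probability at most $Ce^{-h/2}$. If it
does not, and if there is no escape and no long path, then $H_0(\xi_T)\le2\beta T+h$. \qed

\section{The lower bound: Proof of Proposition \ref{prop:lower}}\label{sec:lower}

Here $L=\ell-2h$ and $Y_t=y(X_t)-2\beta_Lt$. We use without further comment that
$e^{\beta_Ly}\asymp e^y$ on $I$ and that $T(L^{-2}-L'^{-2})=O(1)$. Replacing $A$ by a subset, we
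may assume that
\begin{equation}\label{eq:M}
M:=\sum_{x\in A}e^{y(x)}\in\big[e^{\ell-h}/\ell,\ 2e^{\ell-h}/\ell\big].
\end{equation}
In particular $|A|\le e^{2\ell/3}$.
\smallskip

\noindent\textit{Step 1: A pruned genealogy.} Consider a branching population with one root for
each site of $A$. Each individual has its own copy of the death, release and removal marks and
of the outgoing arrows. Its sterile state is defined by these marks and equals $1$ at time $0$.
It lives from its birth until its next death mark, and each active arrow during its life creates
a child. This genealogy is independent of the exchange marks.

To an individual $v$ we attach a line $X^v$, started from the site of its root. Its schedule
lists the births of $v$ and of its ancestors. The \textit{label of $v$} is the label followed by
$X^v$ after the birth of $v$.

We examine the individuals in order of birth, and the roots are \textit{retained}. Any other
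individual $v$ is retained if:
\begin{itemize}
\item its parent is retained;
\item $X^v$ is confined up to the birth of $v$;
\item its label is not the label of an individual retained earlier.
\end{itemize}
The marks of a label play no role until an individual is retained on it. We may therefore take
the marks of each retained individual to be those of its label in Subsection
\ref{subsec:graph}. The lines of the retained individuals alive at time $T$ are then open paths
with distinct endpoints. Define
\[
F(X)=e^{Y_T}\one_{\{X\text{ is successful}\}},\qquad
Z=\sum_{v\text{ retained, alive at }T}F(X^v).
\]
It suffices to prove that $Z\ge cM$ with probability at least $1-Ce^{-\theta h}$.

We need three facts on the mean measures of the unpruned genealogy.
\begin{itemize}
\item[(G1)] A root has on average $m(T)$ descendants alive at time $T$, itself included. Under
the normalised mean measure, their schedule is a Poisson process of rate $b$.
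\item[(G2)] Consider the triples $(v,t,v')$ where $v$ is alive at time $T$ and has a given root,
$t$ is a time of its schedule, and $v'$ is born before $t$. If $v'$ has the same root, suppose
that the two schedules first differ at a time $s<t$. Let $u$ be the maximum of $s$ and of the
birth time of $v'$. The mean measure of $(s,t,u)$ is at most
\[
Ce^T\,ds\,dt\,\nu_s(du),\qquad\nu_s(du)=\delta_s(du)+e^{u-s}\one_{\{u>s\}}\,du .
\]
If $v'$ has another given root, the mean measure of $(t,u)$ is at most $Ce^T\,dt\,\nu_0(du)$.
\item[(G3)] The mean number of pairs alive at time $T$, with the same given root, whose
schedules first differ in $ds$, is at most $Ce^se^{2(T-s)}ds$.
\end{itemize}
Fact (G1) follows from the Mecke formula, since each birth on a line is due to a different
individual. For (G2) and (G3), observe that each individual gives birth at a bounded rate. By
\eqref{eq:m}, whatever its sterile state at time $s$, it thus has at most $Ce^{u-s}$ descendants
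on average at time $u$. In (G2), the time $s$ is either a birth on the line of $v$, or another
birth from an individual of that line. Both kinds have bounded intensity.

Schedules which are not short contribute negligible terms. The bounds below are uniform over
short schedules, so they can be integrated against (G1)--(G3).
\smallskip

\noindent\textit{Step 2: The mean without pruning.} Let
$\mu=m(T)\sum_{x\in A}\E_x[F(B)]$. We have $T/L^2\ge c\log N$. So in the sine expansion of the
Brownian kernel killed outside $(0,L)$, the first term has relative error $O(N^{-c})$ at time
$T$. The transverse conditions have probability at least $c$. Hence \eqref{eq:girs} gives
$\mu\asymp M$.

Moving the boundaries by $O(\eps)$ changes this first term, and the transverse probability, by
factors $1+O(N^{-c})$. So the same is true of $\mu$ when $F$ is replaced by $F^\pm$. By Lemma
\ref{lem:couple}, the sum of $F(X^v)$ over all individuals alive at time $T$ has mean
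$(1+O(N^{-c}))\mu$.

Since $\psi\asymp\ell$ at both ends of a successful path, \eqref{eq:girs} also gives
\begin{equation}\label{eq:spine}
e^T\,\E_x\big[F^+(B)\,G(Y)\big]\le Ce^{y(x)}E^\psi_{y(x)}[G(Y)]
\qquad\text{for all }G\ge0 .
\end{equation}

\noindent\textit{Step 3: The mass lost by pruning.} Suppose that $v$ is alive at time $T$, has a
successful line, and is not retained. At the first birth on its line which is not retained, at
time $t$ say, $X^v$ lands on the label of a retained individual $v'$. Let $s,u$ be as in (G2),
with $s=0$ if the roots differ. Retained individuals have distinct labels, so the two lines
first meet after $s$ at time $t$. Moreover $X^{v'}$ is confined on $[s,u]$. We bound the mean of
the sum of $F(X^v)$ over these $v$, and first dispose of three cases.
\begin{itemize}
\item If $t\le N^{-1/3}$, (G1) gives the bound $CN^{-1/3}\mu$.
\item If the roots differ and $N^{-1/3}<t\le1$, (G2) and \eqref{eq:meet1} give
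$C|A|\,n^{-5/6}\mu\le N^{-c}\mu$.
\item If the roots agree and $t-s\le1$, they give
$CT\mu\int_0^1(1+N^2\tau)^{-d/2}d\tau\le N^{-c}\mu$.
\end{itemize}

In the remaining cases $t-s\ge1$. We apply \eqref{eq:meet2}, where $F'$ indicates confinement
up to time $u'=u\wedge(t-1)$. Let $Y'$ be the longitudinal coordinate of $B'$ in the moving
frame. Condition on $B$, and put $y'=Y'_s$ and $y=Y_t$, both in $[-1,L+1]$. We have to estimate
\[
U=\frac1n\int_{[s,t]}\nu_s(du)\
\E\Big[\one_{\{Y'\in I\text{ on }[s,u']\}}\,e^{-c|B'_{t-1}-B_t|^2}\ \Big|\ B\Big].
\]
The transverse coordinates contribute a factor $C(t-s)^{-k/2}$. For the longitudinal one, apply
\eqref{eq:girs} on $[s,t-1]$. The Gaussian factor times $e^{\beta_L(y'-Y'_{t-1})}$ is at most
$Ce^{y'-y}e^{-|Y'_{t-1}-y|/2}$. For the free motion on $[u',t-1]$, we have
\[
E^0_p\big[e^{-|Y_\tau-y|/2}\big]\le2e^{\tau/4}e^{-|p-y|/2}.
\]
Therefore $e^{u-s}$ times the longitudinal expectation is at most
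\[
Ce^{-(t-u)/2}\,e^{y'-y}\int q_{u'-s}(y',p)\,e^{-|p-y|/2}\,dp .
\]

By Lemma \ref{lem:bm}(a), the last integral is bounded. If $y'-y\ge\ell/20$, it is at most
$C\psi(y')\psi(y)/\ell^3$. Indeed, where $|p-y'|\ge\ell/40$ we use Lemma \ref{lem:bm}(b) and
$\psi(p)\le\psi(y)+\pi|p-y|$. Elsewhere $|p-y|\ge\ell/40$, and the exponential is at most
$e^{-\ell/80}$. Integrating over $u$ and using \eqref{eq:balance}, we obtain
\[
U\le C\Big(\frac T{t-s}\Big)^{k/2}e^{y'-y-\ell}
\Big(\psi(y')\psi(y)+\ell^3\one_{\{y'-y<\ell/20\}}\Big).
\]

Let $s\in[i,i+1]$ and $t\in[j,j+1]$ with $i,j$ integers, and define
\[
\Lambda_{ij}=e^{-h}\Big(\frac T{1+j-i}\Big)^{k/2}\Gamma_{ij},\qquad
\Lambda_j=e^{-h}\Big(\frac T{1+j}\Big)^{k/2}\Gamma_j .
\]
If the roots agree, then $y'=Y_s$. We write $e^{y'-y-\ell}=e^{-2h}e^{-(L-y')-y}$, and half of
the exponent absorbs the last bracket. Thus $U\le C\Lambda_{ij}$. If the roots differ, we sum
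over the root of $v'$ using \eqref{eq:M} and $\psi(y')\le C\ell$. The indicator forces
$y>\ell/4$, and the sum of the $U$'s is at most $C\Lambda_j$.

The means of the $\Lambda$'s may be large, so we truncate. Consider the individuals $v$ lost
through a given pair $(i,j)$. Those for which $\Lambda_{ij}(X^v)>1$ are all counted, by (G1). For
the others we count triples, by (G2) and \eqref{eq:meet2}, with the indicator of
$\{\Lambda_{ij}\le1\}$ included in the functional. A perturbation of size $\eps$ changes
$\Lambda_{ij}$ by a factor at most $2$. So by \eqref{eq:spine} the two contributions are at most
\[
C\sum_{x\in A}e^{y(x)}E^\psi_{y(x)}[1\wedge\Lambda_{ij}]
\le C\sum_{x\in A}e^{y(x)}E^\psi_{y(x)}\big[\Lambda_{ij}^{1/d}\big].
\]
The same holds with $\Lambda_j$ for distinct roots. Now $k/(2d)<1/2$ and $T\asymp\ell^3$. By
Lemma \ref{lem:bm}(d), the sum over all $0\le i\le j<T$ is at most
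\[
C\mu\,e^{-h/d}\bigg(\frac1{\ell^6}\sum_{i\le j}\Big(\frac T{1+j-i}\Big)^{1/2}
+\frac1{\ell^3}\sum_j\Big(\frac T{1+j}\Big)^{1/2}\bigg)\le C\mu\,e^{-h/d}.
\]
Since $h\le\ell/100$, we have $N^{-c}\le e^{-\theta h}$ for a small $\theta\in(0,1/d]$. We have
proved that
\begin{equation}\label{eq:EZ}
\E Z\ge(1-Ce^{-\theta h})\mu .
\end{equation}

\noindent\textit{Step 4: The second moment.} The lines of two distinct retained individuals
never meet after they have separated, so Lemma \ref{lem:couple} applies to them. By Step 2, the
pairs with distinct roots contribute at most $(1+O(N^{-c}))\mu^2$ to $\E Z^2$. The diagonal
contributes at most $Ce^{0.55\ell}\mu\le N^{-c}\mu^2$.

By \eqref{eq:girs} and Lemma \ref{lem:bm}(a), a Brownian path at height $p$ at time $s$ has final
weight of mean at most $Ce^{-(T-s)}e^p\psi(p)/\ell$. So by (G3) and \eqref{eq:girs}, the pairs
with a common root contribute at most
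\[
C\sum_{x\in A}e^{y(x)}\int_0^Tds\int q_s(y(x),p)\,\frac{e^p\psi(p)^2}{\ell^2}\,dp
\le CMT\Big(\frac{e^L}{\ell^4}+e^{3L/4}\Big)\le CM\frac{e^L}\ell .
\]
Here we used Lemma \ref{lem:bm}(b) for $p\ge3L/4$, and Lemma \ref{lem:bm}(a) otherwise. By
\eqref{eq:M}, $e^L/\ell\le e^{-h}M$. Thus $\E Z^2\le(1+Ce^{-\theta h})\mu^2$. Together with
\eqref{eq:EZ}, this gives $\E(Z-\mu)^2\le Ce^{-\theta h}\mu^2$. Hence
$\Pb(Z<\mu/2)\le Ce^{-\theta h}$. \qed

\section{From one block to infinite time: Proof of Theorem \ref{th:main}}\label{sec:iterate}

In this section $R_t=\max\{y(x):x\in\xi_t\}$, in the units of Section \ref{sec:outline}.

\subsection{The upper bound on the speed}
Let $S_j=\sum_i\exp(H_i(\xi_{jT})/16)$, so that $S_0<\infty$. Given $\xi_{jT}\neq\emptyset$ and
a cell $i$, put
\[
G_i=\max_{i'}\big(H_{i'}(\xi_{jT})-|i-i'|\big).
\]
Proposition \ref{prop:upper} applies with the origin moved to the centre of $Q_i$, at height
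$G_i$. It gives
\[
\E\big[e^{H_i(\xi_{(j+1)T})/16}\mid\mathcal F_{jT}\big]\le Ce^{(2\beta T+G_i)/16}
\le Ce^{2\beta T/16}\sum_{i'}e^{(H_{i'}(\xi_{jT})-|i-i'|)/16}.
\]
Summing over $i$ yields $\E S_j\le S_0(Ce^{2\beta T/16})^j$. Now
$R_{jT}\le\ell+16\log S_j$. By Markov's inequality and the Borel--Cantelli lemma,
\[
\limsup_{j\to\infty}\frac{R_{jT}}{jT}\le2\beta+\frac CT\qquad\text{a.s.}
\]

For fixed $N$, Lemma \ref{lem:first}(ii) shows that $\E|\xi_t|$ grows at most polynomially in
$t$. Its proof, with death marks ignored, also shows that some open path issued from $\xi_{jT}$
moves by $\sqrt j$ before time $(j+1)T$ with probability at most
$C\,\E|\xi_{jT}|\,e^{CT-2\sqrt j}$. This is summable, so the bound extends to all times.

\subsection{The lower bound on the speed}
\noindent\textit{Step 1: One block.} Start from a seed at $p$, with the sterile field restarted
from $\omega\equiv1$; this only removes open paths. Let $h$ be the least integer level at which
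the event of Proposition \ref{prop:lower} occurs. Put $\Xi=2h+\log(1/c_0)$, and $\Xi=\infty$ if
there is no such level. There is a constant $\kappa>0$ such that
\begin{equation}\label{eq:Xi}
\E\big[e^{\kappa\Xi};\ \Xi<\infty\big]\le C,\qquad\Pb(\Xi=\infty)\le N^{-c}.
\end{equation}
We have $0\le2(\beta-\beta_L)T\le h$. So if $\Xi<\infty$, the set $A'$ is a seed at
$p+2\beta T-u$, for every $u\in[\Xi,\ell/10]$.
\smallskip

\noindent\textit{Step 2: Reaching a prescribed position.} Let $\nu=\lceil\ell^2\rceil$, let
$K\ge1$ be a large constant, and let $K'\in\{K,2K\}$. We repeat Step 1 $\nu$ times, obtaining
variables $\Xi_1,\dots,\Xi_\nu$ which satisfy \eqref{eq:Xi} conditionally on the past. Define
\[
D_0=0,\qquad D_j=(D_{j-1}+\Xi_j-K')^+ .
\]
At the $j$th step choose $u=\max(\Xi_j,K'-D_{j-1})$. As long as the $\Xi$'s are finite, we then
have a seed at $p+j(2\beta T-K')-D_j$ at time $jT$. By \eqref{eq:Xi}, for $v\ge0$,
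\[
\Pb(v<D_j<\infty)\le e^{-\kappa v}\sum_{i\ge1}\big(Ce^{-\kappa K}\big)^i .
\]
Let $\eps_0>0$. We can choose $K$, independently of $N$, such that for large $N$, with
probability at least $1-\eps_0$, all $D_j$ are at most $\ell$ and $D_\nu=0$. On this event there
is a seed at $p+\nu(2\beta T-K')$ at time $\nu T$. It is reached by open paths which stay in the
tube
\begin{equation}\label{eq:tube}
|z|\le2W,\qquad\big|y-p-(2\beta-K'/T)\,t\big|\le C\ell .
\end{equation}

We now make this event local. Call an arrow at $(x,t)$ \textit{locally active} if it is strong,
or if the label at its tail satisfies the following. It has seen a removal mark at a time
$s>(t-\nu)^+$, has seen no release mark since, and has stayed within distance $\nu$ of $x$ during
$[s,t]$. A locally active arrow is active, whatever $\omega_0$ is.

Conversely, an arrow which is active for one of our restarted sterile fields is locally active,
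unless its label has spent a time $\nu$ without a removal mark or has moved by $\nu$ within time
$\nu$. This has probability at most $Ce^{-c\nu}$, while the tube contains on average at most
$N^C$ arrows. So with probability at least $1-2\eps_0$, the final seed is reached by paths which
stay in \eqref{eq:tube} and use only locally active arrows. This event depends only on the marks
of $[0,\nu T]$ which lie within distance $4\nu$ of the tube, in the moving frame.
\smallskip

\noindent\textit{Step 3: Oriented percolation.} For integers $0\le i\le j$, say that $(i,j)$ is
\textit{wet} if $\xi_{j\nu T}$ contains a seed at
\[
j\nu(2\beta T-2K)+i\nu K .
\]
Apply Step 2 with both values of $K'$. Given $\mathcal F_{j\nu T}$, a wet site $(i,j)$ makes
both $(i,j+1)$ and $(i+1,j+1)$ wet through a local event of probability at least $1-4\eps_0$.
Since $K\ge1$ and $\ell=o(\nu)$, these events are conditionally independent for sets of indices
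$i$ at distance more than $10$.

By \cite{LSS}, a family of Bernoulli variables with fixed range of dependence, and with means
close enough to $1$, dominates an independent family of density as close to $1$ as we wish. We
apply this at each level $j$, as in \cite[Section 4]{D}. If $\eps_0$ is a small absolute
constant and $(0,0)$ is wet, there is then an infinite oriented path of such events with
probability at least $1/2$. The corresponding tubes contain wild sites at all times. Hence, with
probability at least $1/2$, the event
\[
\mathcal S=\Big\{\liminf_{t\to\infty}R_t/t\ge2\beta-2K/T\Big\}
\]
occurs.

Seeds exist, since the region in their definition contains at least $cn$ sites of weight at
least $e^{\ell/3}$. From any configuration with a wild site, a translate of a seed is formed
within one unit of time with a probability bounded below by a positive number depending on $N$.
So $\Pb(\mathcal S\mid\mathcal F_j)$ is bounded away from $0$ on $\{\xi_j\ne\emptyset\}$,
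uniformly in the integer $j$. In particular the process survives with positive probability. By
L\'evy's zero-one law, $\mathcal S$ occurs almost surely on survival.

Returning to the original units multiplies speeds by $\sqrt a$. Since
$\beta=1-\pi^2/(2\ell^2)+O(\ell^{-4})$ and $T\asymp\log^3N$, Theorem \ref{th:main} is proved.
\qed

\begin{proof}[Proof of Corollary \ref{cor:ball}]
Apply Theorem \ref{th:main} to a finite set of directions which is $\log^{-3}N$-dense in the
unit sphere. The upper bounds confine $\xi_t/(Nt)$ to a bounded set for large $t$. Its support
function is then Lipschitz with a bounded constant. So it lies within $C\log^{-3}N$ of $c_N$ in
every direction.
\end{proof}

\end{document}
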